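\documentclass[onecolumn,tightenlines,aps,floatfix]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\bx}{\mathbf x}\newcommand{\bp}{\mathbf p}
\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}\newcommand{\bu}{\mathbf u}
\newcommand{\br}{\mathbf r}\newcommand{\be}{\mathbf e}
\newcommand{\bw}{\mathbf w}\newcommand{\ba}{\mathbf a}
\newcommand{\bW}{\mathbf W}\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hks}{h_{\mathrm{KS}}}

\begin{document}

\title{Chaos and Vanishing Noise}
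\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hamiltonian system in contact with a heat bath obeys a Langevin
equation. Lyapunov exponents can be discontinuous under perturbation,
so the exponents of this equation need not resemble those of the
isolated system, however weak the contact. We prove that, as the damping
tends to zero at fixed temperature, the sum of the positive exponents
converges to the Kolmogorov--Sinai entropy of the Hamiltonian flow in
the canonical ensemble. This holds in every dimension and for every
$C^3$ confining potential satisfying mild growth conditions. No
hyperbolicity, ergodicity or nondegeneracy is assumed. We also bound the
error of the finite-time approximation to this sum, and determine the
limit of each individual exponent when the potential is analytic, or
smooth and nonseparable.
\end{abstract}

\maketitle

\section{Introduction}

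Chaos in a Hamiltonian system is measured by its Lyapunov exponents
(LEs). Real systems are never quite isolated, and it is usually taken for
granted that weak contact with an environment changes the exponents only
slightly. This is far from obvious. An LE is an infinite-time limit, and
an arbitrarily small perturbation can cancel the growth by occasionally
turning expanding directions into contracting ones. For area-preserving
maps that are not uniformly hyperbolic, suitable $C^1$-small perturbations
do just that~\cite{bochi}. One would like to know whether thermal noise
can do the same.

He and Habib~\cite{hh} studied the LEs of the Langevin equation that
arises from an oscillator heat bath. They stressed that the noisy system
samples the canonical distribution, whereas the isolated one stays on an
energy surface, so that the limit of vanishing coupling is singular.
Their main result is a formula for the maximal LE, obtained by replacing
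the Hessian of the potential by its time average. From it they concluded
that chaos is impossible in one dimension and possible in more. The
replacement is not valid, however. As we note in
Section~\ref{sec:model}, it never gives a positive exponent in any
dimension. By contrast, Baxendale~\cite{bax} has proved that a
one-dimensional quartic oscillator with small damping $\gamma$ has a
positive LE of order $\gamma^{1/3}$, as asserted in Ref.~\cite{ain}.

Sharp weak-noise asymptotics of this kind are available for certain
integrable systems~\cite{bg,bax,kps} (see also Ref.~\cite{lk}). Without
integrability, methods based on Fisher information give lower bounds
under Lie bracket conditions~\cite{bbps,llz}, but these bounds do not keep
the exponent away from zero as the noise vanishes. Bounds of order one
are known for noisy maps that expand strongly on most of phase
space~\cite{bxy}. General semicontinuity theorems for the
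entropy~\cite{cy,lz} bound it from above.

The closest earlier results are those of Young~\cite{young}, Ledrappier
and Young~\cite{ly}, and Froyland, Gonz\'alez-Tokman and Quas~\cite{fgq}.
They prove that the LEs of a matrix product are stable when the matrices
themselves receive absolutely continuous random perturbations. Thermal
noise is not of this type. It acts only on the momenta and drops out of
the linearized equation. It affects the tangent map only through third
derivatives of the potential, which may vanish on open sets or respect
a splitting of the variables.

In this paper we determine the weak-coupling limit for a general
potential. Let $\lambda_i(\gamma)$ be the LEs of the Langevin equation
with $n$ degrees of freedom, $\chi_i$ those of the isolated system, which
are functions on phase space, and $\mu$ the canonical distribution. Our
main result is
\begin{equation}\label{main}
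 \lim_{\gamma\to0}\ \sum_{\lambda_i>0}\lambda_i(\gamma)
 =\int(\chi_1+\dots+\chi_n)\,d\mu\equiv\hks .
\end{equation}
Thus the canonical average should be applied to the Hamiltonian
exponents, and not to the Hessian. The phase space may be divided between
regular and chaotic motion in any way.

We treat additive white noise at a fixed temperature, acting on every
momentum. Nearby trajectories feel the same realization, so the noise is
external in the terminology of Ref.~\cite{hh}. We do not decide whether
$\hks>0$ for a given potential, which is a separate question about the
deterministic flow.

Section~\ref{sec:model} sets up the model and gives the easy upper bound
in Eq.~\eqref{main}. Section~\ref{sec:log} shows that the Hamiltonian
growth rates persist up to any multiple of the time $\log(1/\gamma)$. In
Section~\ref{sec:general} we prove that the sum of the first $n$ exponents
is within $C\log(2t/\gamma)/t$ of its mean value at time $t$, which yields
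Eq.~\eqref{main}. In Section~\ref{sec:nonsep} we show that
$\lambda_i\to\int\chi_i\,d\mu$ for each $i$ when the potential is
nonseparable, and we find the limits for all analytic potentials. The
strategy of joining blocks of logarithmic length comes from
Refs.~\cite{ly,fgq}. The main new ingredient is the use of time dilation
in Section~\ref{sec:general}, which replaces any nondegeneracy assumption.

Vectors are set in bold and matrices in script, as in Ref.~\cite{hh}.
Angle brackets denote the average over the noise and the initial
condition. The constant $C$ may change from line to line. It depends on
the potential, the dimension, the temperature and any explicitly fixed
parameters, but never on $\gamma$ or $t$.

\section{Langevin Model and its Lyapunov Spectrum}
\label{sec:model}

Let $\bx$ range over a connected open subset $\Omega$ of $\mathbb R^n$ or
of a flat torus, and let $H=|\bp|^2/2+U(\bx)$. We fix the temperature
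$T>0$ and set $k_B=1$. Throughout, $U\geq0$ is of class $C^3$, and
\begin{equation}\label{assume}
 \{U\leq E\}\ \text{is compact},\qquad
 \sum_{i=1}^3\|D^iU\|\leq C(1+U)^m,\qquad
 \int_\Omega(1+U)^je^{-U/T}d\bx<\infty
\end{equation}
for some $m\geq1$ and all $E$ and $j$. Up to an additive constant, this
covers smooth periodic potentials, polynomials that tend to infinity, and
harmonically trapped Lennard-Jones particles in two or three dimensions.

The phase point $\bxi=(\bx,\bp)$ obeys
\begin{equation}\label{langevin}
 d\bx=\bp\,dt,\qquad
 d\bp=-\nabla U(\bx)\,dt-\gamma\bp\,dt+\sigma\,d\bW,\qquad
 \sigma^2=2\gamma T,
\end{equation}
where $\bW$ is a standard $n$-dimensional Wiener process and
$0\leq\gamma\leq1$. The drift of $H$ is at most $\gamma nT$, so solutions
exist for all time. The probability measure $d\mu\propto e^{-H/T}d\bxi$ is
stationary for every $\gamma$, and we always draw $\bxi(0)$ from it. The
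drift and noise coefficients of $(1+H)^j$ are bounded by $C(1+H)^j$, so
stationarity and Doob's inequality give, for each fixed $j$,
\begin{equation}\label{moment}
 \Big\langle\sup_{s\leq t}\,[1+H(\bxi(s))]^j\Big\rangle\leq Ct,
 \qquad t\geq1 .
\end{equation}

An infinitesimal displacement obeys
$\ddot{\mathbf\Delta}+\gamma\dot{\mathbf\Delta}=-\cA\mathbf\Delta$, where
$\cA$ is the Hessian of $U$ at $\bx(t)$. Following Ref.~\cite{hh}, we put
$\bz=e^{\gamma t/2}\mathbf\Delta$ and $\bv=\dot\bz$, so that
\begin{equation}\label{linear}
 \frac{d}{dt}\begin{pmatrix}\bz\\ \bv\end{pmatrix}
 =\cM\begin{pmatrix}\bz\\ \bv\end{pmatrix},\qquad
 \cM=\begin{pmatrix}0&\cI\\ \cB&0\end{pmatrix},\qquad
 \cB=\frac{\gamma^2}{4}\cI-\cA .
\end{equation}
The propagator $\cQ(t,s)$ of this equation is symplectic.

For a symplectic matrix $\cG$, let $\psi_k(\cG)=\log\|\wedge^k\cG\|$ be
the sum of the logarithms of its $k$ largest singular values. This is
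subadditive under products and concave in $k$. Singular values come in
reciprocal pairs, so $\psi_k(\cG^{-1})=\psi_k(\cG)\geq0$ and
$\psi_0=\psi_{2n}=0$. Moreover,
\begin{equation}\label{apriori}
 \psi_k(\cQ(t,s))\leq k\int_s^t\|\cM\|\,ds',\qquad\text{and hence}\qquad
 \langle\psi_k(\cQ(t,s))^2\rangle^{1/2}\leq C(t-s).
\end{equation}
We define
\begin{equation}\label{Sdef}
 S_k(\gamma,t)=\frac1t\langle\psi_k(\cQ(t,0))\rangle,\qquad
 S_k(\gamma)=\lim_{t\to\infty}S_k(\gamma,t)=\inf_tS_k(\gamma,t).
\end{equation}

By the subadditive ergodic theorem, $\psi_k(\cQ(t,0))/t$ converges almost
surely and in the mean. For $\gamma>0$ the process is ergodic, and the
limit is the constant
\begin{equation}
 S_k(\gamma)=\lambda_1(\gamma)+\dots+\lambda_k(\gamma)+k\gamma/2 .
\end{equation}
The exponents are paired, $\lambda_i+\lambda_{2n+1-i}=-\gamma$, so the sum
of the positive ones is within $n\gamma/2$ of $S_n(\gamma)$. For
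$\gamma=0$ the limit is a function $X_k=\chi_1+\dots+\chi_k$ of the initial
point, constant along Hamiltonian trajectories, and
$S_k(0)=\int X_k\,d\mu$. In particular $S_n(0)=\hks$. Pesin's
formula~\cite{pesin}, applied on the invariant sets $\{H\leq E\}$,
identifies this number with the Kolmogorov--Sinai entropy of the flow; we
use that fact only to name it.

The prescription of Ref.~\cite{hh} is to replace $\cA$ in
Eq.~\eqref{linear} by its mean. Integration by parts gives
\begin{equation}\label{meanA}
 \langle\cA\rangle=T^{-1}\langle\nabla U\,(\nabla U)^{\mathsf T}\rangle ,
\end{equation}
which is positive semidefinite. The averaged equation therefore describes
damped harmonic oscillators or free particles, and cannot detect chaos.

One half of our result is immediate. For fixed $\bW$ and $\bxi(0)$, the
trajectory on $[0,t]$ is continuous in $\gamma$. By Eq.~\eqref{apriori},
so is $S_k(\gamma,t)$. Taking the infimum over $t$ gives
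\begin{equation}\label{upper}
 \limsup_{\gamma\to0}S_k(\gamma)\leq S_k(0).
\end{equation}

For the other half we need a standard way of comparing random paths.
Suppose that a nonanticipating process $\tilde\bx$ obeys
Eq.~\eqref{langevin} with an extra force $\bu(s)$ up to a stopping time
$\tau$, and with no extra force afterwards. Suppose also that its initial
law is at total variation distance $\delta_0$ from $\mu$. Then the laws of
$\tilde\bx$ and $\bx$ on $[0,t]$ satisfy
\begin{equation}\label{girsanov}
 d_{\mathrm{TV}}(\tilde\bx,\bx)\leq\delta_0+\frac1{2\sigma}
 \Big\langle\int_0^{\min(\tau,t)}|\bu|^2ds\Big\rangle^{1/2}.
\end{equation}
Indeed, $\tilde\bx$ is the solution driven by $\bW+\sigma^{-1}\int\bu\,ds$.
By Girsanov's theorem, the law of this process has entropy at most
$\langle\int|\bu|^2ds\rangle/2\sigma^2$ relative to Wiener
measure~\cite{lehec}. We apply this conditionally on the initial point and
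use Pinsker's inequality.

\section{Growth on Logarithmic Timescales}
\label{sec:log}

A noisy trajectory is guaranteed to follow a Hamiltonian one only for a
small multiple of $\log(1/\gamma)$. We now show that the growth rates
survive for any multiple. The argument is an elementary case of the
avalanche principle of Goldstein and Schlag~\cite{gs}.

Fix $K>0$ and an energy $E$, put $t=K\log(1/\gamma)$, and work on the
event $H(\bxi(0))\leq E$. Let $\Lambda$ bound $\cM$ and its first
derivative on a compact neighborhood of $\{H\leq E+1\}$. Choose an integer
$J\geq\max(2,24\Lambda K)$, independent of $\gamma$, and divide $[0,t]$
into $J$ blocks of length $\ell=t/J$. Then
$e^{6\Lambda\ell}\leq\gamma^{-1/4}$. Write $\bxi_j=\bxi(j\ell)$ and
$\cG_j=\cQ((j+1)\ell,j\ell)$.

It\^o's formula gives
$\langle|H(\bxi_j)-H(\bxi_0)|\rangle\leq C(\gamma t+\sqrt{\gamma t})$.
Outside an event of vanishing probability we therefore have
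$H(\bxi_j)\leq E+1$ for all $j$, and also
$\sup_{s\leq t}|\bW(s)|\leq\gamma^{-1/8}$. By Gronwall's inequality, the
noisy trajectory then stays within $C\gamma^{3/8}e^{2\Lambda\ell}$ of the
Hamiltonian trajectory from $\bxi_j$ for a time $2\ell$. On any subinterval
of this period, the noisy and Hamiltonian propagators $\cG$ and $\cG^0$
satisfy
\begin{equation}
 \|\cG(\cG^0)^{-1}-\cI\|\leq C\ell\gamma^{3/8}e^{6\Lambda\ell}
 \leq C\ell\gamma^{1/8}\to0 .
\end{equation}

Each $\bxi_j$ has law $\mu$. So does its image under the Hamiltonian flow
for time $\ell$, and $X_k$ has the same value at both points. It follows
that for $0\leq j\leq J-2$ and all $k$, each of
\begin{equation}\label{three}
 \frac{\psi_k(\cG_j)}{\ell},\qquad\frac{\psi_k(\cG_{j+1})}{\ell},\qquad
 \frac{\psi_k(\cG_{j+1}\cG_j)}{2\ell}
\end{equation}
differs from $X_k(\bxi_j)$ by an amount that tends to zero in probability.
Consecutive pairs share a block, so all these quantities converge in
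probability to $X_k(\bxi_0)$. Given any sequence $\gamma\to0$, we pass to
a subsequence on which they converge almost surely.

Suppose first that $\theta=\chi_k(\bxi_0)-\chi_{k+1}(\bxi_0)>0$. The ratio
of the second to the first singular value of $\wedge^k\cG_j$ is
$\exp(\psi_{k+1}-2\psi_k+\psi_{k-1})=e^{-\theta\ell+o(\ell)}$. Hence there
are unit vectors $\ba_j$ and $\bw_j$ with
\begin{equation}
 \frac{\wedge^k\cG_j}{\|\wedge^k\cG_j\|}
 =\ba_j\bw_j^{\mathsf T}+O(e^{-\theta\ell/2}).
\end{equation}
By the convergence of the quantities \eqref{three}, the product of two
consecutive matrices of this form has norm $e^{-o(\ell)}$. Thus
$|\bw_{j+1}\cdot\ba_j|=e^{-o(\ell)}$. Since $J$ is fixed, the product of
all of them has norm
$\prod_j|\bw_{j+1}\cdot\ba_j|+O(e^{-\theta\ell/2})=e^{-o(\ell)}$. This says
that $\psi_k(\cQ(t,0))/t\to X_k(\bxi_0)$.

The same limit holds trivially for $k=0$ and $k=2n$. Between consecutive
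indices already treated, $X_k$ is linear in $k$ while $\psi_k$ is concave.
So $\liminf\psi_k(\cQ(t,0))/t\geq X_k(\bxi_0)$ for every $k$. Applying
Fatou's lemma and then letting $E\to\infty$, we obtain
\begin{equation}\label{logtime}
 \liminf_{\gamma\to0}S_k\big(\gamma,K\log(1/\gamma)\big)\geq S_k(0)
 \qquad\text{for all $k$ and all $K>0$.}
\end{equation}

\section{Systems with General Potentials}
\label{sec:general}

It remains to rule out cancellations at later times. For $\psi_n$, a large
cancellation requires a solution of $\ddot\bz=\cB\bz$ that nearly vanishes
at both ends of a time interval. We first show that such solutions are
rare, and then make the connection precise. In this section $\gamma>0$ and
$t\geq1$.

Consider the Hilbert space of functions $\bz:[0,t]\to\mathbb R^n$ that
vanish at both ends, with norm $\|\dot\bz\|_2$. On it,
$|\bz(s)|\leq\sqrt t\,\|\dot\bz\|_2$. Define the quadratic forms
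\begin{equation}\label{form}
 I_\kappa(\bz)=\int_0^t\big[\kappa|\dot\bz|^2
 +\bz\cdot\cB(\bx(s))\bz\big]\,ds,\qquad\kappa\geq\tfrac12 .
\end{equation}
Let $N_t(\kappa;\bx)$ be the number of negative eigenvalues of $I_\kappa$;
it is nonincreasing in $\kappa$. The operator representing $I_1$ is the
identity plus a compact operator. Let $g_t\leq1$ be the distance from zero
to its spectrum. Changing $\kappa$ shifts this spectrum rigidly, so
\begin{equation}\label{count}
 \Prob(g_t<\epsilon)\leq
 \langle N_t(1-\epsilon;\bx)\rangle-\langle N_t(1+\epsilon;\bx)\rangle .
\end{equation}
Put $b_t=\int_0^t\|\cB\|\,ds$. Orthonormal functions $\bz_i$ satisfy
$\sum_i|\bz_i(s)|^2\leq nt$, by Bessel's inequality. Summing
$I_\kappa(\bz_i)<0$ over the negative eigenfunctions gives
\begin{equation}\label{Nbound}
 N_t(\kappa;\bx)\leq2ntb_t,\qquad\langle N_t(\kappa;\bx)^2\rangle\leq Ct^4 .
\end{equation}

Our aim is the estimate
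\begin{equation}\label{wegner}
 \int_t^{t+2}\Prob(g_s<\epsilon)\,ds\leq Ct^3(\epsilon/\gamma)^{1/4}.
\end{equation}
Bounds of this type are known as Wegner estimates~\cite{wegner}. The idea
of proving them through a collective deformation of the randomness, when
local deformations are not monotone, goes back to Klopp~\cite{klopp}. Our
deformation is to run the trajectory slightly faster. We may assume that
$t^3(\epsilon/\gamma)^{1/4}$ is below any prescribed constant, since
otherwise Eq.~\eqref{wegner} is trivial.

Let $c=1+2\epsilon$ and $\by(s)=\bx(cs)$. For $\epsilon\leq1/8$ we have
$c^2(1-2\epsilon)\geq1+\epsilon$, so a change of variable in
Eq.~\eqref{form} gives
\begin{equation}\label{dilate}
 N_t(1-2\epsilon;\by)=N_{ct}\big(c^2(1-2\epsilon);\bx\big)
 \leq N_{ct}(1+\epsilon;\bx).
\end{equation}
This relation holds whatever the potential. The faster path obeys
\begin{equation}
 d\dot\by=-c^2\nabla U(\by)\,ds-c\gamma\dot\by\,ds+c^{3/2}\sigma\,d\bW',
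 \qquad\bW'(s)=c^{-1/2}\bW(cs).
\end{equation}
Its noise amplitude differs from $\sigma$, so Eq.~\eqref{girsanov} does not
apply to it. We remove the excess noise with a correction much smaller
than $\epsilon$,
\begin{equation}
 \br(s)=(c^{3/2}-1)\,\sigma\int_0^s(s-s')\,e^{-(s-s')/\epsilon}\,d\bW'(s').
\end{equation}
This process satisfies
\begin{equation}\label{rmoments}
 d\dot\br=-\Big(\frac{2\dot\br}{\epsilon}+\frac{\br}{\epsilon^2}\Big)ds
 +(c^{3/2}-1)\sigma\,d\bW',\qquad
 \langle|\br|^2\rangle\leq C\sigma^2\epsilon^5,\qquad
 \langle|\dot\br|^2\rangle\leq C\sigma^2\epsilon^3 .
\end{equation}
In particular,
$\langle\sup_{s\leq t}|\br|^2\rangle
\leq2\int_0^t\langle|\br||\dot\br|\rangle\,ds\leq Ct\epsilon^4$.

Let $\tau$ be the first time $s$ at which $|\br(s)|\geq\epsilon^{3/2}$ or
$[1+H(\bxi(cs))]^{4m}\geq1/\epsilon$. The last bound and
Eq.~\eqref{moment} give $\Prob(\tau\leq t)\leq Ct\epsilon$. Before $\tau$,
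the segment from $\by$ to $\by-\br$ lies in $\Omega$, and the first three
derivatives of $U$ are at most $C\epsilon^{-1/4}$ on it. Indeed, by
Eq.~\eqref{assume} these bounds hold along the segment as long as
$U\leq U(\by)+1$, and they allow $U$ to rise by only $C\epsilon^{5/4}$.

Set $\tilde\bx=\by-\br$ up to time $\tau$, and continue it by
Eq.~\eqref{langevin}, driven by $\bW'$. Before $\tau$ it obeys that
equation with the extra force
\begin{equation}
 \bu=\nabla U(\by-\br)-c^2\nabla U(\by)-(c-1)\gamma\dot\by
 -\gamma\dot\br+\frac{2\dot\br}{\epsilon}+\frac{\br}{\epsilon^2}.
\end{equation}
The first three terms together are at most $C\epsilon^{3/4}$. The others
have mean square at most $C\sigma^2\epsilon$, by Eq.~\eqref{rmoments}. The
initial point is $(\bx(0),c\bp(0))$, so $\delta_0\leq C\epsilon$.
Equation~\eqref{girsanov} now gives
\begin{equation}\label{close}
 d_{\mathrm{TV}}(\tilde\bx,\bx)+\Prob(\tau\leq t)\leq C\delta,\qquad
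 \delta=(t\epsilon/\gamma)^{1/2}.
\end{equation}

When $\tau>t$, replacing $\by$ by $\tilde\bx$ changes the form
\eqref{form} by at most
$C\epsilon^{5/4}t^2\|\dot\bz\|_2^2\leq\epsilon\|\dot\bz\|_2^2$. On this
event, Eq.~\eqref{dilate} therefore implies
\begin{equation}
 N_t(1-\epsilon;\tilde\bx)\leq N_t(1-2\epsilon;\by)
 \leq N_{ct}(1+\epsilon;\bx).
\end{equation}
Write $F(t)=\langle N_t(1+\epsilon;\bx)\rangle$. For any $Y>0$ we have
$N\leq\min(N,Y)+N^2/Y$. Using Eq.~\eqref{close} on the first term and
Eq.~\eqref{Nbound} on the second, we find
\begin{equation}
 \langle N_t(1-\epsilon;\bx)\rangle\leq F(ct)+CY\delta+Ct^4/Y .
\end{equation}
With $Y=t^2\delta^{-1/2}$, Eq.~\eqref{count} becomes
$\Prob(g_t<\epsilon)\leq F(ct)-F(t)+Ct^{9/4}(\epsilon/\gamma)^{1/4}$.
Finally, $0\leq F(s)\leq Cs^2$, so
\begin{equation}
 \int_t^{t+2}[F(cs)-F(s)]\,ds\leq\int_{t+2}^{c(t+2)}F(s)\,ds
 \leq C\epsilon t^3 .
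\end{equation}
This proves Eq.~\eqref{wegner}. Its left side is also at most $2$.
Integrating the smaller of the two bounds against $d\epsilon/\epsilon$
gives
\begin{equation}\label{loggap}
 \int_t^{t+2}\langle\log(1/g_s)\rangle\,ds\leq C\log(2t/\gamma).
\end{equation}

We now relate $g_t$ to the propagator. Write $\cQ=\cQ(t,0)$ in $n\times n$
blocks $\cQ_{ij}$. If $g_t>0$, no nonzero solution of $\ddot\bz=\cB\bz$
vanishes at both ends, so $\cQ_{12}$ is invertible. Since $\cQ$ is
symplectic,
\begin{equation}\label{factor}
 \cQ=\begin{pmatrix}\cI&0\\ \cQ_{22}\cQ_{12}^{-1}&\cI\end{pmatrix}
 \begin{pmatrix}0&\cQ_{12}\\ -(\cQ_{12}^{-1})^{\mathsf T}&0\end{pmatrix}
 \begin{pmatrix}\cI&0\\ \cQ_{12}^{-1}\cQ_{11}&\cI\end{pmatrix}.
\end{equation}
Up to sign, $\cQ_{12}^{-1}$, $\cQ_{12}^{-1}\cQ_{11}$ and
$\cQ_{22}\cQ_{12}^{-1}$ are blocks of the map that sends the end values of
a solution to its end velocities.

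To bound this map, take a solution with $|\bz(0)|,|\bz(t)|\leq1$. Write it
as its linear interpolant plus a function $\boldsymbol\zeta$ that vanishes
at both ends. The functional $I_1(\boldsymbol\zeta,\cdot)$ has norm at most
$b_t\sqrt t$, so $|\boldsymbol\zeta(s)|\leq tb_t/g_t$. The velocity
$\dot\bz$ has time average at most $2$ in length, and total variation at
most $b_t\sup|\bz|$. The three matrices therefore have norm at most
$R=2+b_t(1+tb_t/g_t)$.

Each outer factor in Eq.~\eqref{factor} has $\psi_n\leq n\log(1+R)$. The
middle one has $\psi_n\leq\log|\det\cQ_{12}|+2n\log R$. Also,
$\det\cQ_{12}$ is an entry of $\wedge^n\cQ$. Hence
\begin{equation}\label{det}
 \log|\det\cQ_{12}|\leq\psi_n(\cQ)\leq\log|\det\cQ_{12}|+4n\log(1+R),
\end{equation}
where
$\langle\log(1+R)\rangle\leq C\log2t+\langle\log(1/g_t)\rangle$
by Jensen's inequality.

Next we join two intervals. By Eq.~\eqref{loggap}, we can choose a
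nonrandom $s\in[t,t+1]$ for which the means of both $\log(1/g_s)$ and
$\log(1/g_{2s})$ are at most $C\log(2t/\gamma)$. The matrices
$\cQ'=\cQ(s,0)$ and $\cQ''=\cQ(2s,s)$ have the same law, and
\begin{equation}\label{join}
 (\cQ''\cQ')_{12}=\cQ''_{12}\,\cJ\,\cQ'_{12},\qquad
 \cJ=(\cQ''_{12})^{-1}\cQ''_{11}+\cQ'_{22}(\cQ'_{12})^{-1}.
\end{equation}
Let $\bz$ solve $\ddot\bz=\cB\bz$ on each half, with $\bz(0)=\bz(2s)=0$ and
$\bz(s)=\bw$. Its velocity drops by $\cJ\bw$ at time $s$. So on $[0,2s]$ we
have $I_1(\bz,\boldsymbol\eta)=\cJ\bw\cdot\boldsymbol\eta(s)$ for every
test function $\boldsymbol\eta$. It follows that
$g_{2s}\|\dot\bz\|_2\leq\sqrt{2s}\,|\cJ\bw|$. Since
$|\bw|\leq\sqrt{2s}\,\|\dot\bz\|_2$, we get
$|\det\cJ|\geq(g_{2s}/2s)^n$.

Taking determinants in Eq.~\eqref{join} and using both sides of
Eq.~\eqref{det}, we conclude that
\begin{equation}
 \langle\psi_n(\cQ(2s,0))\rangle\geq2\langle\psi_n(\cQ(s,0))\rangle
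 -C\log(2t/\gamma).
\end{equation}
By Eq.~\eqref{apriori}, replacing $s$ by $t$ costs only a constant. Thus
$S_n(\gamma,2t)\geq S_n(\gamma,t)-C\log(2t/\gamma)/t$. Summing this over
the times $t,2t,4t,\dots$ gives
\begin{equation}\label{finite}
 0\leq S_n(\gamma,t)-S_n(\gamma)\leq\frac{C\log(2t/\gamma)}{t}.
\end{equation}
The logarithm cannot be removed. For a free particle on a circle,
$\cQ_{12}=(2/\gamma)\sinh(\gamma t/2)$, and the difference is at least
$[\log(1/\gamma)-1]/t$ when $t\geq1/\gamma$.

Now put $t=K\log(1/\gamma)$ in Eq.~\eqref{finite}. With
Eq.~\eqref{logtime}, this gives $\liminf S_n(\gamma)\geq S_n(0)-C/K$, where
$C$ does not depend on $K$. Letting $K\to\infty$ and recalling
Eq.~\eqref{upper}, we find that $S_n(\gamma)\to S_n(0)$. This is
Eq.~\eqref{main}.

The convergence also holds along individual trajectories, whatever the
relation between $t$ and $\gamma$. Suppose that $S_k(\gamma)\to S_k(0)$ for
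some $k$. Cut $[0,t]$ into blocks of a fixed length $\ell$, and average the
subadditive bound over the position of the first cut. This gives
\begin{equation}
 \frac{\psi_k(\cQ(t,0))}{t}\leq
 \frac1t\int_0^t\frac{\psi_k(\cQ(s+\ell,s))}{\ell}\,ds
 +\frac kt\Big(\int_0^\ell+\int_t^{t+\ell}\Big)\|\cM\|\,ds .
\end{equation}
The difference between the two sides is nonnegative, with mean at most
$S_k(\gamma,\ell)-S_k(\gamma)+C\ell/t$. By stationarity, the mean distance
from the right side to $t^{-1}\int_0^tX_k(\bxi(s))\,ds$ is at most
$\langle|\psi_k(\cQ(\ell,0))/\ell-X_k(\bxi(0))|\rangle+C\ell/t$. Both
bounds vanish if we let $(\gamma,t)\to(0,\infty)$ and then
$\ell\to\infty$. Therefore
\begin{equation}\label{joint}
 \lim_{(\gamma,t)\to(0,\infty)}\Big\langle\Big|
 \frac{\psi_k(\cQ(t,0))}{t}-\frac1t\int_0^tX_k(\bxi(s))\,ds
 \Big|\Big\rangle=0 .
\end{equation}

We have proved the following for every $C^3$ potential satisfying
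Eq.~\eqref{assume}, in every dimension.
\begin{enumerate}
\item The finite-time estimate \eqref{finite} holds for all $t\geq1$ and
 $0<\gamma\leq1$.
\item The sum of the positive LEs tends to $\hks$ as $\gamma\to0$, and
 Eq.~\eqref{joint} holds for $k=n$.
\item If $\hks>0$, then $\liminf_{\gamma\to0}\lambda_1(\gamma)\geq\hks/n$.
 If $\hks=0$, then $\lambda_1(\gamma)\to0$. Both statements follow from
 $S_n/n\leq S_1\leq S_n$.
\end{enumerate}

\section{Systems with Nonseparable Potentials}
\label{sec:nonsep}

We turn to the individual exponents, for which separation of variables
matters. Take two identical uncoupled systems. With noise, the maximal LE
of the pair equals that of one copy. Without noise, it is the larger of two
independent samples of $\chi_1$, and so has a greater mean than $\chi_1$
unless $\chi_1$ is constant.

Let $U$ now be $C^\infty$. We call a point $\bx$ \emph{nonseparable} if
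$D^3U(\bx)\neq0$ and the matrices $\partial^\alpha\cA(\bx)$,
$|\alpha|\geq0$, have no common invariant subspace other than $0$ and
$\mathbb R^n$. This condition is open, because finitely many of the
matrices suffice to verify it and the set of subspaces of each dimension
is compact. We assume that almost every Hamiltonian trajectory reaches a
nonseparable point at some positive time.

The first step is algebraic. Fix a nonseparable point and set $\gamma=0$.
Let $\mathfrak g$ be the Lie algebra generated by the matrices
$(\ad\cM)^l\partial^\alpha\cM$ with $l\geq0$ and $|\alpha|\geq1$. We claim
that
\begin{equation}\label{sp}
 \mathfrak g=\mathfrak{sp}(2n,\mathbb R).
\end{equation}
Identify the right side with the quadratic forms in $(\bz,\bv)$ under the
Poisson bracket. Then $\mathfrak g$ is stable under brackets with
$h=(|\bv|^2+\bz\cdot\cA\bz)/2$, and it contains $q_\cC=\bz\cdot\cC\bz/2$
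for each $\cC=\partial^\alpha\cA$ with $|\alpha|\geq1$. The identity
$\{q_{\cC'},\{q_\cC,h\}\}=\cC'\bz\cdot\cC\bz$ shows that it also contains
the forms belonging to all positive powers of $\cC$.

We use a device familiar from the geometry of Lagrangian submanifolds:
choose the first coordinate axis to maximize the cubic form $D^3U$ on the
unit sphere. Call the maximum $\nu>0$. The first-order condition says that
this axis is an eigenvector of $\partial_1\cA$ with eigenvalue $\nu$. The
second-order condition says that the other eigenvalues are at most
$\nu/2$. The projection on the axis is thus a polynomial in
$\partial_1\cA$ without constant term, and $z_1^2\in\mathfrak g$.

Two brackets with $h$ now put $z_1v_1$ and $v_1^2-\sum_jA_{1j}z_1z_j$ in
$\mathfrak g$. The operator $\{z_1v_1,\cdot\}$ multiplies $v_1^2$ by $2$
and each $z_1z_j$ by $-1$ or $-2$, so $v_1^2\in\mathfrak g$ as well. Let
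$Z$ be the space of linear forms $w$ with $z_1w\in\mathfrak g$. For
$w,w'\in Z$, the identities
\begin{align}
 \{z_1w,v_1^2\}&=2v_1w+2\{w,v_1\}z_1v_1,\nonumber\\
 \{z_1w,v_1w'\}&=ww'+\{z_1,w'\}v_1w+\{w,v_1\}z_1w'+\{w,w'\}z_1v_1
\end{align}
show in turn that $v_1w$ and $ww'$ lie in $\mathfrak g$.

Let $f$ be $h$ or an element of $\mathfrak g$. From
$\{z_1^2,f\}=2z_1\{z_1,f\}$ we get $\{z_1,f\}\in Z$. Then
$z_1\{w,f\}=\{z_1w,f\}-w\{z_1,f\}$ shows that $Z$ is stable under brackets
with $f$. So if $\ba\cdot\bz\in Z$, then $\ba\cdot\bv\in Z$ and
$(\partial^\alpha\cA\,\ba)\cdot\bz\in Z$ for all $|\alpha|\geq0$. Since
$z_1\in Z$, nonseparability forces $Z$ to contain every linear form. This
proves Eq.~\eqref{sp}.

The second step is to show that varying the path can undo any exact
cancellation. Fix $1\leq k\leq n$, and let $\pi$ be the action of the
symplectic group on the span of the isotropic $k$-vectors in
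$\wedge^k\mathbb R^{2n}$. We use the same letter for the action of its Lie
algebra. This representation is irreducible~\cite{fh}. The first $k$
singular directions of a symplectic matrix can be chosen to span an
isotropic subspace, so $\psi_k(\cG)=\log\|\pi(\cG)\|$.

Let $\by_0$ be a Hamiltonian path on $[0,L]$ that meets a nonseparable
point at a time $s_0\in(0,L)$. For nonzero matrices $\cP$ and $\cR$, and
any nearby path $\by$ with propagator $\cQ[\by]$, put
\begin{equation}
 \cF(\by)=\cP\,\pi(\cQ[\by])\,\cR .
\end{equation}
We claim that, at $\gamma=0$,
\begin{equation}\label{nonflat}
 \partial_a^j\cF(\by_0+a\be)\big|_{a=0}\neq0
\end{equation}
for some $j\geq0$ and some smooth function $\be$ supported inside $(0,L)$.

Suppose not. By polarization, all mixed directional derivatives of $\cF$
at $\by_0$ vanish. They are sums of time-ordered integrals with bounded
kernels, so they also vanish when the directions are step functions.
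Choose $0<s_1<\dots<s_j<L$, and shift the path by a constant vector on
each interval $[s_i,s_i+\eta]$. For $|\alpha_i|\geq1$, the derivative
$\partial^{\alpha_i}$ of $\pi(\cQ(s_i+\eta,s_i))$ with respect to this
vector is $\eta\,\pi(\partial^{\alpha_i}\cM)+O(\eta^2)$. Dividing the mixed
derivative of $\cF$ by $\eta^j$ and letting $\eta\to0$, we obtain
\begin{equation}\label{words}
 \cP\,\pi(\cQ(L,s_0))\;\pi(\cN_{\alpha_j}(s_j))\cdots
 \pi(\cN_{\alpha_1}(s_1))\;\pi(\cQ(s_0,0))\,\cR=0,
\end{equation}
where
$\cN_\alpha(s)=\cQ(s,s_0)^{-1}\,\partial^\alpha\cM(\by_0(s))\,\cQ(s,s_0)$.

We may differentiate Eq.~\eqref{words} in each $s_i$ and then let all
$s_i\to s_0$. The equation thus holds for every product, including the
empty one, formed from the matrices
\begin{equation}
 \cN_\alpha^{(l)}(s_0)=(d/ds-\ad\cM)^l\,\partial^\alpha\cM\,\big|_{s=s_0}.
\end{equation}
Each of these is $(-\ad\cM)^l\partial^\alpha\cM$ plus nested commutators
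containing fewer than $l$ undifferentiated factors $\cM$. By the Jacobi
identity and induction on $l$, they generate $\mathfrak g$. The products,
applied to the range of $\pi(\cQ(s_0,0))\cR$, therefore span a nonzero
subspace invariant under $\mathfrak g$. By Eq.~\eqref{sp} and
irreducibility, this is the whole space. Then $\cP=0$, a contradiction.
This proves Eq.~\eqref{nonflat}.

The third step makes this quantitative. By our assumption, we can choose
$L$ and a compact set $\Gamma$ of phase points, with $\mu(\Gamma)$ as close
to $1$ as we wish, whose Hamiltonian paths all meet a nonseparable point
during $(0,L)$. Normalize $\|\cP\|=\|\cR\|=1$. The derivative in
Eq.~\eqref{nonflat} is continuous in $\gamma$, $\cP$, $\cR$ and the path,
the last in the uniform norm.

By compactness there are $\rho>0$ and finitely many triples $(f,\be,j)$,
with $f$ an entry of $\cF$ and $|\be|\leq1$, that have the following
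property. To each $(\bxi,\cP,\cR)$ with $\bxi\in\Gamma$ we can measurably
assign one triple for which
\begin{equation}
 |\partial_a^jf(\by+a\be)|\geq\rho
\end{equation}
whenever $\gamma\leq\rho$, $|a|\leq\rho$, and $\by$ is within $\rho$ of the
Hamiltonian path from $\bxi$. We take $\rho$ so small that all these paths
stay in a compact subset of $\Omega$.

A function whose $j$th derivative, $j\geq1$, is at least $\rho$ in modulus
on an interval has modulus below $\delta$ only on a set of length at most
$C_j(\delta/\rho)^{1/j}$~\cite{ccw}. For $j=0$ the set is empty once
$\delta<\rho$. So there is $\theta>0$ such that, in all these cases and for
$\delta\leq1$,
\begin{equation}\label{sublevel}
 \big|\{a\in[-\rho,\rho]:\|\cF(\by+a\be)\|<\delta\}\big|
 \leq C_\Gamma\delta^\theta .
\end{equation}

Return now to the Langevin trajectory, with $0<\gamma\leq\rho$. Call a
window $[s,s+L]$ \emph{good} if $\bxi(s)\in\Gamma$ and, throughout the
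window, $\bx$ stays within $\rho$ of the Hamiltonian path from $\bxi(s)$.
Let $\cP$ and $\cR$ be any matrices of unit norm determined by a finite
stretch of the trajectory outside the window. Let $\mathsf E$ be the set of
trajectories for which the window is good, a given triple is assigned, and
$\|\cP\pi(\cQ(s+L,s))\cR\|<\delta$.

Adding $a\be$ inside the window changes none of $\bxi(s)$, $\cP$ and $\cR$.
For any trajectory, the values $a\in[0,\rho]$ with $\bx+a\be\in\mathsf E$
therefore form a set of length at most $C_\Gamma\delta^\theta$. To see
this, apply Eq.~\eqref{sublevel} centered at any one such value.

Next use Eq.~\eqref{girsanov} with $\tilde\bx=\bx-a\be$, stopped as soon as
the window fails to be good. The extra force is
$\nabla U(\bx-a\be)-\nabla U(\bx)-a(\ddot\be+\gamma\dot\be)$, which is at
most $C_\Gamma a$ in the window and zero outside it. If $\bx\in\mathsf E$
there is no stopping, and $\tilde\bx+a\be\in\mathsf E$. Hence
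\begin{equation}
 \Prob(\bx\in\mathsf E)\leq\Prob(\bx+a\be\in\mathsf E)
 +C_\Gamma a\gamma^{-1/2}.
\end{equation}
Averaging over $0\leq a\leq\rho\delta^{\theta/2}$ gives
$\Prob(\bx\in\mathsf E)\leq C_\Gamma\delta^{\theta/2}\gamma^{-1/2}$. We sum
over the triples and integrate against $d\delta/\delta$, using also that
the total probability is at most one. Restoring the norms, we obtain
\begin{equation}\label{glue}
 \Big\langle\mathbf 1_{\mathrm{good}}\,
 \log\frac{\|\cP\|\,\|\cR\|}{\|\cP\,\pi(\cQ(s+L,s))\,\cR\|}\Big\rangle
 \leq C_\Gamma\log(2/\gamma).
\end{equation}

Finally, fill a long time interval with windows of length $L$, separated
by blocks of length $t=K\log(1/\gamma)$. Removing the good windows cuts the
interval into pieces. At each good window apply Eq.~\eqref{glue}, taking
for $\cR$ the image under $\pi$ of the propagator from time $0$ to the
window, and for $\cP$ that of the piece which follows it. The logarithms
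telescope. So the mean of $\psi_k$ for the whole interval is at least the
mean of its sum over the pieces, less $C_\Gamma\log(2/\gamma)$ per window.

Every piece contributes a nonnegative amount, and a block between two good
windows is itself a piece. We discard the other blocks, bounding their
mean contribution by Eq.~\eqref{apriori} and the Cauchy--Schwarz
inequality. As the interval becomes infinite we find
\begin{equation}
 (t+L)S_k(\gamma)\geq tS_k(\gamma,t)
 -Ct\,\Prob(\text{a window is not good})^{1/2}-C_\Gamma\log(2/\gamma),
\end{equation}
where $C$ does not depend on $\Gamma$, and neither constant depends on $K$.
As $\gamma\to0$ the probability tends to $1-\mu(\Gamma)$, and
Eq.~\eqref{logtime} gives
\begin{equation}
 \liminf_{\gamma\to0}S_k(\gamma)\geq
 S_k(0)-C\sqrt{1-\mu(\Gamma)}-C_\Gamma/K .
\end{equation}
We let $K\to\infty$ and then $\mu(\Gamma)\to1$. Together with
Eq.~\eqref{upper}, this proves that $S_k(\gamma)\to S_k(0)$ for all
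$k\leq n$. Taking differences in $k$ gives the first $n$ exponents, and
pairing gives the rest.

For real-analytic $U$ the assumption of nonseparability can be dropped.
The Hessians are symmetric, so $\mathbb R^n$ is an orthogonal sum of
minimal subspaces $V$ invariant under every $\cA(\bx)$.
Equation~\eqref{linear} splits accordingly. Let $\lambda_i^V$ and
$\chi_i^V$ be the exponents of the part on $V\oplus V$. If $\cA$ is
constant on $V$, it is nonnegative there by Eq.~\eqref{meanA}, and so
$\lambda_i^V\to0=\chi_i^V$.

Otherwise, note that $D^3U$ vanishes whenever two of its arguments lie in
different summands. Its restriction to $V$ is therefore not identically
zero, and by analyticity it is nonzero almost everywhere. Also, a subspace
invariant under all $\partial^\alpha\cA$ at one point is invariant under
every $\cA(\bx)$, by analytic continuation. Hence almost every point is
nonseparable for the restricted matrices. The proofs of
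Eqs.~\eqref{upper} and \eqref{logtime}, and those of this section, then
apply unchanged with all matrices restricted to $V\oplus V$.

Under Eq.~\eqref{assume}, we have thus established the following.
\begin{enumerate}
\item If $U$ is smooth and almost every Hamiltonian trajectory reaches a
 nonseparable point, then
 \begin{equation}\label{each}
  \lim_{\gamma\to0}\lambda_i(\gamma)=\int\chi_i\,d\mu,\qquad i=1,\dots,2n,
 \end{equation}
 and Eq.~\eqref{joint} holds for every $k$.
\item In particular, Eq.~\eqref{each} holds for every analytic potential
 whose Hessian is neither constant nor block diagonal in a fixed
 orthonormal basis.
\item For an arbitrary analytic potential,
 $\lambda_i^V(\gamma)\to\int\chi_i^V\,d\mu$ for each $V$ and $i$. The
 maximal LE tends to $\max_V\int\chi_1^V\,d\mu$.
\end{enumerate}

\section{Conclusion}

Our aim was to find what becomes of the Lyapunov spectrum when a heat bath
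is gradually removed. For a general potential, the sum of the positive
exponents tends to the entropy of the isolated system in the canonical
ensemble. For nonseparable potentials, each exponent tends to the canonical
average of its Hamiltonian counterpart. At weak damping these formulas take
the place of the averaged-Hessian formula of Ref.~\cite{hh}. The mechanism
behind the general result is that a slightly faster trajectory is nearly as
probable as the original one, and the change of speed shifts the spectrum
of the linearized problem by a definite amount.

The results also delimit what weak thermal noise can do. It cannot suppress
Hamiltonian chaos that occupies a set of positive measure. It can induce
chaos in a regular system, as in Ref.~\cite{bax}, but the exponent then
vanishes with the coupling. The maximal LE stays bounded away from zero as
$\gamma\to0$ exactly when $\hks>0$.

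Several questions are not settled here. We obtain no rate of convergence in
Eq.~\eqref{main}, because Section~\ref{sec:log} relies on the ergodic
theorem for the Hamiltonian flow. We have not determined the individual
limits for smooth potentials that separate in part of phase space only.
Finally, Eq.~\eqref{girsanov} requires that the noise be able to mimic a
small extra force. Baths with a sharp frequency cutoff, and baths attached
to only a few degrees of freedom, would need a further argument.

\end{document}
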